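\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\len}{\operatorname{len}}

\title{Finding Short Closed Geodesics on Riemannian and Polyhedral Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Croke proved in 1988 that a Riemannian two-sphere of area $A$ carries a closed geodesic of length at most $C\sqrt A$, for a universal constant $C$. The optimal constant is conjectured by Calabi and Croke to be $12^{1/4}\approx1.86$, while the best published one has been Rotman's $4\sqrt2\approx5.66$ since 2006. We lower it to $2\sqrt\pi\approx3.54$: the shortest closed geodesic is at most twice as long as the equator of a round sphere of the same area. The conjecture itself remains open. The proof combines shellings and curve shortening, and uses at most four pieces, which are selected by Helly's theorem. We deduce the same bound for closed quasigeodesics on arbitrary polyhedral spheres.
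\end{abstract}

\section{Introduction}

Every Riemannian two-sphere carries a non-constant closed geodesic, by a theorem of Birkhoff~\cite{birkhoff}. How short can one ask it to be? On the other closed surfaces, a shortest non-contractible loop is a closed geodesic, and the systolic inequalities bound its length in terms of the area~\cite{pu,gromov}. On the sphere there is no such loop. Gromov~\cite{gromov} asked whether the length of a shortest closed geodesic on a closed manifold is nevertheless controlled by the volume.

Let $L$ denote this length for a two-sphere of area $A$. Croke~\cite{croke} proved that $L\le31\sqrt A$. The constant was reduced to $12$ by Sabourau~\cite{sabourau}, to $8$ by Nabutovsky and Rotman~\cite{nr}, and to $4\sqrt2$ by Rotman~\cite{rotman}. To our knowledge this last value has not been improved for general metrics. The round sphere has $L=\sqrt{\pi A}$, but it is not extremal: smoothings of a doubly covered equilateral triangle approach the ratio $L/\sqrt A=12^{1/4}$. The \emph{Calabi--Croke conjecture}~\cite{croke} states that this ratio is the supremum. It is known near the doubled triangle~\cite{balacheff,sabourau2} and under curvature pinching~\cite{abhs}, and is still stated as a conjecture in the recent work~\cite{mr}.

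\subparagraph*{Our results.} We prove two bounds. The first holds without any assumption on the curvature.

\begin{theorem}[Riemannian spheres]\label{thm:smooth}
Every smooth Riemannian two-sphere of area $A$ has a non-constant closed geodesic of length at most $2\sqrt{\pi A}$.
\end{theorem}

Our proof bears some resemblance to the method of Chartier and de Mesmay~\cite{cdm} for polyhedral spheres. They sweep a triangulated sphere one triangle at a time along a shelling, so that no fiber is longer than the sum of the edge lengths. They then shorten the fibers by straightening them inside disks, following Hass and Scott~\cite{hs}, in a way that keeps them weakly simple. The sum of the edge lengths is not bounded in terms of the area.

In our proof, curve shortening comes first. A simple closed curve of length less than $L$ shrinks to a point, and since it stays simple, exactly one of its sides disappears. We call that side \emph{small}. Small disks then play the role of the triangles: two of them can be glued into a small disk when their perimeters add up to less than $L$, and the gluing can never exhaust the sphere. It remains to find a cover with few pieces. After uniformization, a round disk is cut out of the unit sphere by a half-space, and we show that if $L>2\sqrt{\pi A}$, then the half-spaces of the small disks of perimeter less than $L/2$ cover the unit ball. By Helly's theorem four of them suffice, and this gives a contradiction.

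Several of the tools have a history. Using curve shortening to decide towards which side a curve contracts goes back to Croke~\cite{croke}. The use of pairs of loops and figure eights is due to Calabi and Cao~\cite{cc}, Nabutovsky and Rotman~\cite{nr} and Sabourau~\cite{sabourau}. Reasoning on a consistent choice of small sides is the method of Alon, Seymour and Thomas~\cite{ast} for planar separators. Averaging over great circles is Pu's argument~\cite{pu}. Centering a conformal parameterization is due to Hersch~\cite{hersch}, and doing so with a Helly-type theorem appears in the geometric separator theorems~\cite{mttv,st}. What is new here is that we center with respect to the behavior of curve shortening, rather than with respect to a measure.

Our second result returns to the setting of~\cite{cdm}. A \emph{polyhedral sphere} is a sphere glued from finitely many Euclidean polygons. A closed curve on it is a \emph{quasigeodesic} if it is straight away from the vertices, and at each passage through a vertex its two angles are at most $\pi$ if the total angle there is at most $2\pi$, and at least $\pi$ otherwise.

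\begin{theorem}[Polyhedral spheres]\label{thm:poly}
Every polyhedral sphere of area $A$ has a non-constant closed quasigeodesic of length at most $2\sqrt{\pi A}$.
\end{theorem}

The edge-sum bound of~\cite{cdm} can be arbitrarily larger than this, for instance on a long thin box. On the other hand their curve is weakly simple, which we do not claim for ours.

We stress that we do not settle the Calabi--Croke conjecture. Theorem~\ref{thm:smooth} reduces the ratio between the known upper and lower bounds on the optimal constant from about $3.04$ to about $1.90$. The remark at the end of Section~\ref{S:existence} explains where the remaining loss occurs.

\section{Preliminaries}\label{S:prelim}

Until Section~\ref{S:poly}, $S$ is an oriented two-sphere with a smooth metric $g$, scaled so that \emph{its area is one}. We denote by $\omega$ its area form, by $|D|$ the area of a region $D$, and by $L>0$ the length of a shortest non-constant closed geodesic. We have to prove that $L\le2\sqrt\pi$.

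A \emph{closed curve} is a Lipschitz map $c:\mathbb S^1\to S$. We write $\len(c)$ for its length and $\bar c$ for its reverse. It is \emph{short} if $\len(c)<L$. A \emph{homotopy} is a Lipschitz map $H:[0,1]\times\mathbb S^1\to S$, and its \emph{fibers} are the curves $H(\tau,\cdot)$. It is \emph{short} if the supremum of the lengths of its fibers is less than $L$. Its \emph{signed area} is $a(H)=\int H^*\omega$. We say that short curves $c_k$ \emph{converge} to $c$ if they converge uniformly and $\sup_k\len(c_k)<L$. The limit is then short, by lower semicontinuity of the length.

A \emph{disk} is a closed topological disk $D\subset S$ whose boundary is piecewise smooth and has no cusps. We orient $\partial D$ so that $D$ lies on its left, and call $\len(\partial D)$ the \emph{perimeter} of $D$. Two disks \emph{cross} if their boundaries meet in exactly two points, and transversely. Their union and their intersection are then disks.

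We rely on the following two classical theorems.

\begin{theorem}[Birkhoff~\cite{birkhoff}, see also~\cite{cm}]\label{thm:birkhoff}
Let $H$ be a homotopy between two constant curves, so that it defines a map $\mathbb S^2\to S$ of degree $a(H)$. If this degree is not zero, then $S$ has a non-constant closed geodesic of length at most $\sup_\tau\len(H(\tau,\cdot))$.
\end{theorem}

\begin{theorem}[Grayson~\cite{grayson}]\label{thm:grayson}
Let $(c_t)_{t\in[0,T)}$ be the maximal solution of the curve-shortening flow starting from a smooth simple closed curve on $S$. The curves $c_t$ are smooth and simple, and their length is non-increasing. If $T<\infty$, they converge to a point. If $T=\infty$, a subsequence converges to a non-constant closed geodesic.
\end{theorem}

By the maximum principle, two disjoint curves stay disjoint under this flow for as long as both exist (see~\cite{angenent}). We also use Helly's theorem: if finitely many convex subsets of $\mathbb R^3$ have empty intersection, then so do at most four of them.

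Finally, the uniformization theorem lets us identify $S$ conformally with the boundary of the closed unit ball $B\subset\mathbb R^3$. A plane that meets the interior of $B$ cuts $S$ along a \emph{circle}, and the two disks that this circle bounds are \emph{caps}. Lengths and areas always refer to $g$. Every M\"obius transformation of $S$ extends to a projective transformation of $B$, and these extensions act transitively on the interior of $B$ (this is the Klein model of hyperbolic space). We may therefore change the identification so that any prescribed interior point becomes the center. The circles whose planes contain that point then become the great circles.

\section{Curve shortening and shellings}\label{S:shortening}

We begin with straightening inside small balls. The interpolation between an arc and its straightening is the one used in~\cite{cdm}: take a shortest path to a point moving along the arc, then follow the rest of the arc.

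\begin{lemma}\label{lem:local}
Let $c_k$ be short curves converging to $c$, and let $\varepsilon>0$. For $k$ large enough, there is a short homotopy $H$ from $c_k$ to $c$ with $|a(H)|\le\varepsilon$.
\end{lemma}

\begin{proof}
There is a constant $C$ such that, for $\eta$ small enough, every ball of radius $\eta$ is strongly convex and carries a one-form $\lambda$ with $d\lambda=\omega$ and $\|\lambda\|\le C\eta$. Subdivide $\mathbb S^1$ into intervals, each of which is mapped by $c$ into a ball of radius $\eta/2$. For large $k$, the curve $c_k$ maps each interval into the concentric ball of radius $\eta$.

Consider one interval $[t_0,t_1]$. As $\tau$ goes from $t_0$ to $t_1$, replace $c_k|_{[t_0,\tau]}$ by the shortest path between its endpoints. This homotopy is Lipschitz, fixes the endpoints of the arc, stays in the ball and never makes the arc longer than it was initially. By Stokes' theorem its signed area is at most $2C\eta\len(c_k|_{[t_0,t_1]})$ in absolute value. Treating all the intervals, we obtain a short homotopy from $c_k$ to a geodesic polygon $p_k$, with signed area at most $2C\eta L$ in absolute value. In the same way we join $c$ to a polygon $p$.

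The vertices of $p_k$ tend to those of $p$. Moving them along shortest paths gives homotopies from $p_k$ to $p$ whose signed areas tend to zero and whose fibers have length $\len(p)+o(1)$, which is less than $L$ for large $k$. It suffices to choose $\eta$ so that $4C\eta L<\varepsilon$.
\end{proof}

The area enclosed by a closed curve on $S$ is only defined modulo one. The next lemma lifts it to a real number for short curves.

\begin{lemma}\label{lem:phi}
There is a real-valued function $\Phi$ on short curves with the following properties.
\begin{enumerate}
\item It vanishes on constant curves, is invariant under orientation-preserving changes of parameter, and satisfies $\Phi(\bar c)=-\Phi(c)$.
\item If $c$ is the boundary of a Lipschitz $2$-chain $\Sigma$, then $\Phi(c)-\int_\Sigma\omega$ is an integer.
\item If $c_k$ converges to $c$, then $\Phi(c_k)$ tends to $\Phi(c)$.
\end{enumerate}
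\end{lemma}

\noindent\textit{Construction and proof.}
A monotone change of parameter is realized by a homotopy of constant length and zero signed area, so we may parameterize curves at constant speed whenever needed.

Let $c$ be short, and consider the set of curves that can be joined to $c$ by a short homotopy. By the Arzel\`a--Ascoli theorem, a length-minimizing sequence in this set has a convergent subsequence. Its limit belongs to the set by Lemma~\ref{lem:local}, and so has minimal length in it. Since straightening a small arc does not leave the set, the limit is either constant or a closed geodesic. The second case is excluded because it is short. Hence there is a short homotopy $H$ from a constant curve to $c$, and we put $\Phi(c)=a(H)$.

If $H'$ is another such homotopy, then $H$ followed by the reverse of $H'$ is a short homotopy between constant curves, of degree $a(H)-a(H')$. This degree is zero by Theorem~\ref{thm:birkhoff} and the definition of $L$. Thus $\Phi$ is well defined, and the first property follows. The second holds because the integral of $\omega$ over an integral $2$-cycle is an integer. Finally, a short homotopy $H$ from $c_k$ to $c$ has $a(H)=\Phi(c)-\Phi(c_k)$, so the third property follows from Lemma~\ref{lem:local}.\qed

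\begin{lemma}\label{lem:eight}
Let $c_1$ and $c_2$ be loops based at the same point, with $\len(c_1)+\len(c_2)<L$. Then their concatenation satisfies $\Phi(c_1c_2)=\Phi(c_1)+\Phi(c_2)$.
\end{lemma}

\begin{proof}
The defect $\delta(c_1,c_2)=\Phi(c_1c_2)-\Phi(c_1)-\Phi(c_2)$ is an integer, by the second property of $\Phi$. By the third one, it is eventually constant along any uniformly convergent sequence of pairs whose total lengths are bounded by a number less than $L$.

Suppose that some pair has non-zero defect. By the Arzel\`a--Ascoli theorem there is such a pair $(c_1,c_2)$ of minimal total length, the common base point being free. Neither loop is constant, as the defect would then vanish. No sequence of strictly shorter pairs converges uniformly to $(c_1,c_2)$, since its terms would eventually have the same defect.

It follows that $c_1$ and $c_2$ are geodesic loops. Let $u_1,u_2$ be the unit vectors along which the two ends of $c_1$ leave the base point, and let $u_3,u_4$ be those of $c_2$. Moving the base point with velocity $v$ changes the total length at the rate $-\langle v,u_1+u_2+u_3+u_4\rangle$. Therefore $u_1+u_2+u_3+u_4=0$.

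If $u_1+u_2=0$, then $c_1$ is a closed geodesic. Otherwise $\{u_3,u_4\}=\{-u_1,-u_2\}$, because a non-zero vector of the plane is a sum of two unit vectors in at most one way. Then $c_1c_2$ or $c_1\bar c_2$ is a closed geodesic. In both cases we have found a short non-constant closed geodesic, which is impossible.
\end{proof}

We now turn to simple curves. Here it is essential that shortening preserves simplicity. In the smooth setting this is provided by Theorem~\ref{thm:grayson}, which in this respect resembles the disk flow of~\cite{hs,cdm}. For a disk $D$ of perimeter less than $L$, we set
\[
\nu(D)=\Phi(\partial D)-|D|.
\]
By Lemma~\ref{lem:phi}, this is an integer. It does not change when we round the corners of $D$ slightly, or when we deform $D$ smoothly through disks of perimeter less than $L$.

\begin{lemma}\label{lem:sides}
For every disk $D$ of perimeter less than $L$, we have $\nu(D)\in\{0,-1\}$. If $\partial D$ is smooth and $\nu(D)=0$, then the curve-shortening flow shrinks $D$ to a point in finite time.
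\end{lemma}

\begin{proof}
After rounding the corners, we may assume that $\partial D$ is smooth. Its flow cannot subconverge to a closed geodesic, since that geodesic would be short. So it converges to a point in finite time. Let $D_t$ be the corresponding family of disks. Then $\nu(D_t)$ is constant and $\Phi(\partial D_t)$ tends to zero. Either $D_t$ shrinks to the point, in which case $|D_t|\to0$ and $\nu(D)=0$, or its complement does, in which case $|D_t|\to1$ and $\nu(D)=-1$.
\end{proof}

\begin{definition}
A disk $D$ is \emph{small} if its perimeter is less than $L$ and $\nu(D)=0$.
\end{definition}

If $D'$ is the closure of the complement of $D$, then $\nu(D)+\nu(D')=-1$. Thus exactly one side of a short simple closed curve is small. Moreover, caps that shrink to a point are eventually small, since both terms of $\nu$ tend to zero.

The last two lemmas of this section say that a shelling by small disks can be continued as long as the perimeters allow, but can never be completed.

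\begin{lemma}\label{lem:union}
Let $D_1$ and $D_2$ be small disks that cross, with $\len(\partial D_1)+\len(\partial D_2)<L$. Then $D_1\cup D_2$ is small.
\end{lemma}

\begin{proof}
Name the two crossing points $x$ and $y$ so that $\partial D_1=\alpha_1\beta_1$, where $\alpha_1$ goes from $x$ to $y$ outside $D_2$ and $\beta_1$ returns inside $D_2$. Then $\partial D_2=\beta_2\alpha_2$, where $\beta_2$ goes from $x$ to $y$ inside $D_1$ and $\alpha_2$ returns outside $D_1$.

The closed curve $\alpha_1\beta_1\beta_2\alpha_2$ is short. Cut at $x$, it is the concatenation of $\partial D_1$ and $\partial D_2$. Cut at $y$, it is the concatenation of $\beta_1\beta_2=\partial(D_1\cap D_2)$ and $\alpha_2\alpha_1=\partial(D_1\cup D_2)$. Applying Lemma~\ref{lem:eight} twice, we get
\[
\Phi(\partial(D_1\cup D_2))+\Phi(\partial(D_1\cap D_2))=\Phi(\partial D_1)+\Phi(\partial D_2).
\]
Areas satisfy the same identity, and hence
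\[
\nu(D_1\cup D_2)+\nu(D_1\cap D_2)=\nu(D_1)+\nu(D_2)=0.
\]
Both terms on the left are non-positive by Lemma~\ref{lem:sides}, so both vanish.
\end{proof}

\begin{lemma}\label{lem:nocover}
The interiors of two small disks do not cover $S$.
\end{lemma}

\begin{proof}
Suppose that the interiors of the small disks $U$ and $V$ cover $S$. This remains true after a slight rounding of their corners. The boundary of each disk lies in the interior of the other, so the two boundaries are disjoint.

Let both boundaries evolve by the curve-shortening flow. They stay disjoint, so the interiors of $U_t$ and $V_t$ keep covering $S$ while both flows exist. By Lemma~\ref{lem:sides}, $U_t$ and $V_t$ shrink to points at finite times, say $T_U\le T_V$. As $t\to T_U$, the curve $\partial V_t\subset U_t$ converges to a point, so $T_V=T_U$. Just before that time, $S$ is covered by two disks of arbitrarily small area, which is absurd.
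\end{proof}

\section{Existence of a short closed geodesic}\label{S:existence}

The following proposition is the heart of the proof. It does not involve the area, and may be of independent use.

\begin{proposition}\label{prop:center}
There is a point $o$ in the interior of $B$ such that every circle whose plane contains $o$ has length at least $L/2$.
\end{proposition}

\begin{proof}
Call an open half-space $P$ \emph{good} if its boundary plane meets the interior of $B$, and the cap $D=S\cap\overline P$ is small and has perimeter less than $L/2$. Being good is preserved by small perturbations of $P$. Note that $B\cap\overline P$ is the convex hull of $D$.

Suppose that the proposition fails. We claim that the good half-spaces cover $B$. A point of $S$ is the center of a tiny cap, whose half-space is good. An interior point of $B$ lies on the plane of a circle of length less than $L/2$. One of the two sides of this plane is a good half-space, and after a slight translation it contains the point. This proves the claim.

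By compactness, finitely many good half-spaces cover $B$. We perturb them so that their circles are distinct and no two are tangent. The sets $B\setminus P$ are convex and have empty intersection. By Helly's theorem, a minimal subfamily $P_1,\dots,P_m$ covering $B$ has $m\le4$. The interiors of the corresponding caps $D_1,\dots,D_m$ cover $S$. One cap cannot do so, and neither can two, by Lemma~\ref{lem:nocover}. Thus $m\in\{3,4\}$.

Next we show that any two of the caps $D_i$ and $D_j$ cross. Otherwise their circles are disjoint, and we are in one of three cases.
\begin{itemize}
\item The interiors of $D_i$ and $D_j$ cover $S$. This contradicts Lemma~\ref{lem:nocover}.
\item One cap, say $D_i$, lies in the interior of the other. Taking convex hulls gives $B\cap P_i\subset P_j$, so $P_i$ is redundant. This contradicts minimality.
\item The caps are disjoint. Then $D_j$, and hence its convex hull, avoids $\overline{P_i}$. So $B\cap P_i$ and $B\cap P_j$ are disjoint open subsets of $B$. They cover the convex set $B\setminus\bigcup_{k\neq i,j}P_k$, which by connectedness lies in one of them. The other half-space is redundant, and this contradicts minimality again.
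\end{itemize}

Any two of the perimeters add up to less than $L$. By Lemma~\ref{lem:union}, the disk $U=D_1\cup D_2$ is small. So is the disk $V$, defined as $D_3$ if $m=3$ and as $D_3\cup D_4$ if $m=4$. The interiors of $U$ and $V$ cover $S$, in contradiction with Lemma~\ref{lem:nocover}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Choose the identification of $S$ with $\partial B$ so that the point $o$ of Proposition~\ref{prop:center} is the center of $B$. Write $g=\varphi^2g_0$, where $g_0$ is the unit round metric, and let $\mu$ be the area measure of $g_0$. Then $\int\varphi^2\,d\mu=1$, and every great circle has $g$-length at least $L/2$.

A uniformly random point of a uniformly random great circle is uniformly distributed on the round sphere. So the average $g$-length of a great circle is $\frac{2\pi}{4\pi}\int\varphi\,d\mu$. By the Cauchy--Schwarz inequality,
\[
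\frac L2\;\le\;\frac12\int\varphi\,d\mu\;\le\;\frac12\Big(4\pi\int\varphi^2\,d\mu\Big)^{1/2}=\sqrt\pi .
\]
Scaling back to area $A$ gives $L\le2\sqrt{\pi A}$.
\end{proof}

\noindent\textbf{Remark:} The averaging step is an equality for the round metric. The factor two comes from Lemma~\ref{lem:union}, where we pay for two perimeters at once. Some loss is unavoidable at this step: if Proposition~\ref{prop:center} held with $L$ in place of $L/2$, it would give $L\le\sqrt{\pi A}$, which fails near the doubled triangle. Reaching the conjectured constant thus requires more than great circles.

\section{A short closed quasigeodesic on a polyhedral sphere}\label{S:poly}

We deduce the second theorem by smoothing the vertices. The point to check is that the limit of geodesics obeys the angle conditions of~\cite{cdm} at both kinds of vertices.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $S$ be a polyhedral sphere of area $A$. Choose $\rho>0$ so that the closed balls of radius $\rho$ around the vertices are disjoint cones. Around a vertex $v$ of total angle $2\pi\kappa$, the metric is $ds^2+\kappa^2s^2d\theta^2$, where $s$ is the distance to $v$ and $\theta\in\mathbb R/2\pi\mathbb Z$.

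Let $f$ be a smooth function with $f(r)=r$ near $0$, whose derivative lies between $1$ and $\kappa$ and equals $\kappa$ for $r\ge1$. Put $f_\varepsilon(r)=\varepsilon f(r/\varepsilon)$. In the coordinate $s=f_\varepsilon(r)/\kappa$, the smooth metric $dr^2+f_\varepsilon(r)^2d\theta^2$ reads
\[
(\kappa/f_\varepsilon')^2\,ds^2+\kappa^2s^2\,d\theta^2 .
\]
Using it around each vertex, we obtain a smooth sphere $(S,g_\varepsilon)$. The metrics $g_\varepsilon$ are uniformly bi-Lipschitz to the polyhedral one, and agree with it at distance more than $O(\varepsilon)$ from the vertices. In particular their areas tend to $A$.

By Theorem~\ref{thm:smooth}, $g_\varepsilon$ has a non-constant closed geodesic $\gamma_\varepsilon$ of length at most $2\sqrt{\pi A}+o(1)$. Along a subsequence, these curves converge uniformly to a closed curve $\gamma$ of length at most $2\sqrt{\pi A}$, which is straight away from the vertices. Since $f_\varepsilon'>0$, Clairaut's relation shows that during each visit of $\gamma_\varepsilon$ to the ball around $v$, the coordinate $s$ decreases to a single minimum $h$ and then increases back to $\rho$. So $\gamma_\varepsilon$ is not contained in one of these balls. It is not contained in a small flat disk either, and therefore $\gamma$ is not constant.

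A passage of $\gamma$ through $v$ is the limit of such visits with $h\to0$, and consists of two radial segments. By Clairaut's relation again, the total variation of $\theta$ during a visit with $h>0$ is
\[
\Delta=2\int_h^\rho\frac1{f_\varepsilon'}\cdot\frac{h\,ds}{s\sqrt{s^2-h^2}} .
\]
Without the factor $1/f_\varepsilon'$, the right-hand side equals $2\arccos(h/\rho)$, which tends to $\pi$. If $h=0$, the geodesic goes through the pole and $\Delta=\pi$. So every limit value of $\Delta$ lies between $\pi$ and $\pi/\kappa$. The two radial segments thus differ by a rotation around $v$ through a cone angle $\alpha$ that lies between $\kappa\pi$ and $\pi$. There are three cases.
\begin{itemize}
\item If $\kappa>1$, then $\pi\le\alpha\le\kappa\pi$. The two angles of $\gamma$ at $v$ are $\alpha$ and $2\pi\kappa-\alpha$, and both are at least $\pi$.
\item If $1/2<\kappa\le1$, then $\kappa\pi\le\alpha\le\pi<2\pi\kappa$. The two angles are again $\alpha$ and $2\pi\kappa-\alpha$, and both are at most $\pi$.
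\item If $\kappa\le1/2$, the total angle at $v$ is at most $\pi$, and so are both angles of $\gamma$.
\end{itemize}
Hence $\gamma$ is a closed quasigeodesic.
\end{proof}

\end{document}
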